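\documentclass[centertags]{amsart}
\usepackage{amssymb,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\injrad}{injrad}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Uniform Volume Gaps for Maps to Negatively Curved Manifolds}
\author{Claude}
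\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:M\to N$ be a map of nonzero degree between closed $n$-manifolds with $\Ric_M\geq-(n-1)$ and $K_N\leq-1$. We show that $f$ is homotopic to a smooth covering once $\vol(M)-|\deg f|\vol(N)$ is below a constant which involves neither the degree nor a lower curvature bound on $N$. For $n\geq3$ the constant is linear in the injectivity radius of $N$, and this is optimal in dimension three. For $n\geq4$ it can be taken to depend only on $n$ and the simplicial volume of $N$, and then $N$ is diffeomorphic to a hyperbolic manifold. For hyperbolic $N$ and $n\geq8$ it depends on $n$ alone.
\end{abstract}

\maketitle

\section{Introduction}

When can a map of nonzero degree be deformed to a smooth covering? If the target is negatively curved, volume provides a test. Throughout the paper, $f:(M,g)\to(N,g_o)$ is a continuous map of nonzero degree between closed connected oriented manifolds of dimension $n\geq3$, and
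\[
\Ric_g\geq-(n-1)g,\qquad K_{g_o}\leq-1 .
\]
Besson, Courtois and Gallot \cite{BCG95,BCG99} proved that the \emph{excess}
\[
E=\vol_g(M)-|\deg f|\vol_{g_o}(N)
\]
is nonnegative, and that it vanishes only if both metrics are hyperbolic and $f$ is homotopic to a Riemannian covering. The exotic smoothings of Farrell and Jones \cite{FJ} show that a small ratio $E/\vol_g(M)$ does not force a smooth covering. Connell \cite{Con} showed that a small $E$ does, provided $n>4$, $K_g\geq-1$ and $K_{g_o}\geq-\rho^2$. His threshold depends on $n$, $\rho$, the injectivity radius of $g$ and $|\deg f|\,\|N\|$, where $\|N\|$ is the simplicial volume.

Our aim is to remove these dependencies. Set $v(g)=\min_{x\in M}\vol_gB(x,1)$.

\begin{theorem}[Uniform Volume Gap]\label{thm:vol}
There are positive constants $c(n)$ and $c(n,V)$ such that $f$ is homotopic to a smooth covering of degree $|\deg f|$ in each of the following cases.
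\begin{enumerate}
\item $E\leq c(n)\max\bigl\{v(g),\,\min\{1,\injrad(g_o)\}\bigr\}$.
\item $n\geq4$, $\|N\|\leq V$ and $E\leq c(n,V)$.
\item $n\geq8$, $g_o$ is hyperbolic and $E\leq c(n)$.
\end{enumerate}
\end{theorem}

\begin{remarks}\hfill
\begin{itemize}
\item Each of (1) and (2) contains the volume gap theorem of \cite{Con}. For (1), recall that $v(g)\geq c\min\{1,\injrad(g)\}^n$ \cite{Cro}. It is asserted in \cite{Con} that the dependence on $\injrad(g)$ and on $\rho$ is necessary, and (2) shows that it is not. (Shrinking a connected summand, as is done there, destroys the lower curvature bound.)

\item Bessi\`eres, Besson, Courtois and Gallot \cite{BBCG} proved a gap theorem under a Ricci bound for hyperbolic targets, with a constant depending on the diameter of $N$. They treat degree one and indicate an extension to higher degree. Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei \cite{CD} have a topological stability theorem for RCD spaces with locally CAT$(-1)$ targets. Its constant depends on the diameter of the domain and on a lower Ricci bound for the target. Parts (1) and (3) restrict neither diameters nor volumes, and (3) allows both manifolds to be arbitrarily collapsed.

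\item In dimension three the linear bound in (1) is optimal, and the conclusions of (2) and (3) fail. See Example \ref{ex:three}.

\item We do not know whether a gap depending only on $n$ holds for $4\leq n\leq7$, or for targets of variable curvature. We do not treat the entropy version of the problem considered in \cite{Con}.
\end{itemize}
\end{remarks}

The other half of the equality case, that $N$ is hyperbolic, also survives a small excess.

\begin{theorem}[Hyperbolic Rigidity]\label{thm:hyp}
For $n\geq4$ and $V>0$ there is $c'(n,V)>0$ such that if $\|N\|\leq V$ and $E\leq c'(n,V)$, then $N$ and $M$ are diffeomorphic to hyperbolic manifolds.
\end{theorem}

\begin{corollary}\label{cor:minmax}
Let $N$ have dimension $n\geq4$ and admit a negatively curved metric but no hyperbolic one. Then
\[
\inf_{\Ric_g\geq-(n-1)g}\vol_g(N)\;\geq\;\sup_{K_{g_o}\leq-1}\vol_{g_o}(N)+c'(n,\|N\|).
\]
\end{corollary}

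Without any smallness assumption, the excess controls the size of the critical set. For a $C^1$ map $F$, let $T_1(F)$ be the $1$-neighborhood of its critical points. The next result is an analogue of the critical set estimate of \cite{Con}, with dimensional constants.

\begin{theorem}\label{thm:critical}
There is a $C^1$ map $F$ homotopic to $f$ such that
\[
\vol_g(M)\geq|\deg f|\vol_{g_o}(N)+c(n)\vol_g(T_1(F)).
\]
\end{theorem}

The map $F$ is the barycenter of a harmonic family of boundary measures. For homotopy equivalences this variant of the natural map was used by X.~Wang \cite{Wan}. We show that $F$ itself is the covering, using the nondegeneracy theorem of Cheeger, Jiang and Naber \cite{CJN} for harmonic maps.

Part (3) needs a further idea, because a piece of $M$ lying over a thin tube of $N$ has almost no volume. We show that the Ricci bound makes a defect spread outward at the rate $e^{(n-3)R}$, while a hyperbolic tube collapses at most at the rate $e^{kR}$, where $k=\lfloor(n+1)/2\rfloor$. For $n\geq8$ the first rate is the larger. The mechanism plays volume comparison against the sharp Sobolev inequality at infinity. It is borrowed from the rigidity theory of conformally compact manifolds \cite{DJ,LQS}; here it must be carried out at a finite distance and with only integral control of the metric.

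Section \ref{sec:prelim} constructs $F$ and reduces Theorems \ref{thm:critical} and \ref{thm:vol}(1) to a local statement, which is proved in Section \ref{sec:Jac}. Section \ref{sec:thin} studies thin parts and proves Theorem \ref{thm:vol}(2). Section \ref{sec:synthesis} proves Theorem \ref{thm:vol}(3), and Section \ref{sec:applications} contains the remaining results.

\section{Preliminaries}\label{sec:prelim}

Put $m=n-1$ and $\Gamma=\pi_1(N)$, and orient $M$ so that $\deg f>0$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$. Let $V(R)$ be the volume of an $R$-ball in $\Hy^n$. We use the same letter for a map and its lift to the universal covers.

We have $\vol(N)\leq C\|N\|$ \cite{Gro,IY}, so $\|M\|>0$. Gromov's isolation theorem \cite[0.5]{Gro} then gives
\begin{equation}\label{eq:isol}
\max_{x\in M}\vol B(x,1)\geq c .
\end{equation}

\begin{lemma}
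There is an $f_*$-equivariant family $(\nu_x)_{x\in\til M}$ of nonatomic probability measures on $\partial\til N$ with $d\nu_x=P_\theta(x)\,d\nu_{x_0}(\theta)$, where each $P_\theta$ is positive and harmonic and $|\nabla\log P_\theta|\leq m$.
\end{lemma}

\begin{proof}
The existence argument is that of Garnett \cite{Gar}. The measurable equivariant families of probability measures form a nonempty weak-$*$ compact convex set, on which the heat semigroup of $\til M$ acts affinely. The Markov--Kakutani theorem gives a fixed family. For this family $x\mapsto\nu_x(U)$ is harmonic for every Borel set $U$. Harnack's inequality and martingale convergence give harmonic densities. Every positive harmonic function on $\til M$ satisfies $|\nabla\log P|\leq m$, by \cite[Lemma 2.1]{LW}.

The mass of the largest atom of $\nu_x$ is a continuous function on $M$. Suppose it has a positive maximum, attained by an atom $\theta_0$. Then $\nu_x(\{\theta_0\})$ is constant by the maximum principle, so $\theta_0$ has a finite orbit under $f_*\pi_1(M)$. This is impossible, since that subgroup has finite index in $\Gamma$.
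\end{proof}

Let $B_\theta$ be the Busemann functions of $\til N$. As in \cite{BCG95,BCG99}, the function $\int B_\theta\,d\nu_x(\theta)$ has a unique minimum point $F(x)$. The map $F$ is $C^1$ and equivariant, so it descends to a map $M\to N$ homotopic to $f$. At $x\in\til M$ set $\xi=\nabla B_\theta(F(x))$ and $a=-\frac1m\nabla\log P_\theta(x)$, and let
\[
H=\int\xi\otimes\xi,\qquad H'=\int a\otimes a,\qquad L=\int\xi\otimes a,\qquad A=\int\Hess B_\theta ,
\]
all integrals being with respect to $\nu_x$. Then $|\xi|=1$, $|a|\leq1$ and
\begin{equation}\label{eq:dF}
\int\xi\,d\nu_x=0,\qquad\int a\,d\nu_x=0,\qquad A\,dF=mL .
\end{equation}
Lemma \ref{lem:point} below shows that $|\Jac F|\leq1$. Hence the \emph{defect} $\omega=1-\Jac F$ satisfies
\[
\omega\geq0,\qquad\int_M\omega=E .
\]
The following local statement is proved in Section \ref{sec:Jac}.

\begin{theorem}\label{thm:local}
For each $\epsilon>0$ there are $r\in(0,\epsilon)$ and $\delta>0$, depending only on $n$ and $\epsilon$, with the following property. If $x\in M$ and $\fint_{B(x,1)}\omega\leq\delta$, then $d_xF$ is invertible. Moreover, for a lift $\til x$ of $x$, the map $F$ distorts distances on $B(\til x,r)$ by at most $\epsilon r$, and $F(B(\til x,r))\supset B(F(\til x),(1-\epsilon)r)$.
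\end{theorem}

Let $r_0,\delta_0$ be the constants for $\epsilon=10^{-3}$. Call $x$ \emph{good} if $\fint_{B(x,1)}\omega\leq\delta_0$. In particular, $x$ is good if $E\leq\delta_0\vol B(x,1)$.

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Take a maximal $2$-separated set $\{x_j\}$ of points which are not good. The balls $B(x_j,3)$ cover the $1$-neighborhood of all such points, which contains $T_1(F)$. By the Bishop--Gromov inequality,
\begin{equation}\label{eq:bad}
\sum_j\vol B(x_j,3)\leq C\sum_j\vol B(x_j,1)\leq C\delta_0^{-1}E .\qedhere
\end{equation}
\end{proof}

For $y\in\til N$ put
\[
\Gamma_y(t)=\{\gamma\in\Gamma:d(y,\gamma y)\leq t\},\qquad \cN(y)=|\Gamma_y(r_0/4)|,\qquad \ell(y)=\min_{\gamma\neq1}d(y,\gamma y).
\]
The last two functions descend to $N$. Although $g_o$ has no lower curvature bound, a Margulis lemma holds at the images of good points.

\begin{lemma}\label{lem:marg}
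There is $\mu=\mu(n)>0$ such that if $x$ is good and $y=F(x)$, then:
\begin{enumerate}
\item $\Gamma_y(10\mu)$ generates a cyclic group, possibly trivial.
\item $\cN(y)\leq C/\min\{1,\injrad(g_o)\}$ and $\cN(y)\leq C/\min\{1,\ell(y)\}^{n}$. Also $\cN(y')\leq C\cN(y)$ when $d(y,y')\leq r_0/8$.
\item $\vol B(x',1)\geq c/\cN(y)$ for all $x'\in B(x,1)\subset M$. If $E\,\cN(y)\leq c$, then all these points $x'$ are good, and their images cover $B(y,r_0/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:local} and Bishop--Gromov in $\til M$, the closed ball of radius $r_0/2$ about $y$ in $\til N$ has volume at most $C$ and is covered by $C$ balls of radius $r_0/100$. The volume bound gives the second estimate in (2). The covering gives $|\Gamma_y(r_0/2)|\leq C\cN(y)$, and hence the third.

In particular $S=\Gamma_y(r_0/4)$ satisfies $|S^2|\leq C|S|$. By Breuillard, Green and Tao \cite[Corollary 1.7]{BGT}, such a set is covered by a bounded number of cosets of a virtually nilpotent subgroup. In $\Gamma$ this subgroup is cyclic. So each coset meets $S$ in at most $1+r_0/\injrad(g_o)$ elements, which gives the first estimate in (2). If $\mu$ is small, a high power of $\Gamma_y(10\mu)$ lies in $S$. The group generated by $\Gamma_y(10\mu)$ then meets only finitely many of the cosets, and (1) follows.

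Finally, $|\Jac F|\leq1$ gives $\vol B(x,1)\geq\vol B(y,r_0/8)\geq c/\cN(y)$, where the balls are taken in $M$ and $N$. Now (3) follows from Bishop--Gromov.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}(1)]
If $E\leq\delta_0v(g)$, every point is good. Suppose instead that $E\leq c\min\{1,\injrad(g_o)\}$. By \eqref{eq:isol} some point is good. By Lemma \ref{lem:marg}, every point within distance $1$ of a good point is good, so again all points are good. Thus $F$ is a $C^1$ local diffeomorphism, and any sufficiently $C^1$-close smooth map is a covering.
\end{proof}

\section{Jacobian Estimates}\label{sec:Jac}

\begin{lemma}\label{lem:point}
We have $|\Jac F|\leq1$. Where $\omega\leq c$, the polar decomposition $dF=QS$, with $Q$ an isometry and $S$ positive, satisfies
\[
|S-I|^2+|\tr S-n|+|H-\tfrac1nI|^2+|H'-\tfrac1nI|^2+\int\bigl(|\xi-Qa|^2+1-|a|^2\bigr)d\nu_x\leq C\omega .
\]
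\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $L=H^{1/2}TH'^{1/2}$ with $\|T\|\leq1$. By Hessian comparison, $A\geq I-H>0$. Now \eqref{eq:dF} gives
\[
\Jac F=\det T\cdot\det(nH')^{1/2}\cdot\frac{\det(nH)^{1/2}}{\det(\frac nm(I-H))}\cdot\frac{\det(I-H)}{\det A}.
\]
For $n\geq3$ the third factor is at most $1-c|H-\frac1nI|^2$, by \cite[Appendix B]{BCG95}. The second is at most $1-c(1-\tr H')-c|H'-\frac1nI|^2$. So all four factors have modulus at most $1$, and all are at least $1-\omega$ when $\omega$ is small.

This bounds the terms involving $H$, $H'$ and $1-|a|^2$. It also shows that $A=I-H+O(\omega)$ and that $T=T_0+O(\omega)$ for an isometry $T_0$. Hence $dF=T_0+O(\sqrt\omega)$, and
\[
\tr(T_0^*L)=1-\tfrac12|T_0^*H^{1/2}T_0-H'^{1/2}|^2+O(\omega)=1+O(\omega).
\]
Therefore $\int|\xi-T_0a|^2\leq2-2\tr(T_0^*L)=O(\omega)$. Lastly, $Q=T_0+O(\sqrt\omega)$, and $\det S=1-\omega$ yields the bound on $\tr S$.
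\end{proof}

Where $H\leq\frac34I$, the differential $dF$ is bounded, by \eqref{eq:dF}. At such points the estimate of Lemma \ref{lem:point} also holds, trivially, when $\omega>c$, with any isometry $Q$ and $S=Q^*dF$.

\begin{lemma}\label{lem:lip}
If $H\leq\frac12I$ at $x$, then $d(F(x),F(x'))\leq Cd(x,x')$ for all $x'\in B(x,c)$.
\end{lemma}

\begin{proof}
Let $u_\theta(t)$ be the derivative of $B_\theta$ along the unit speed geodesic from $F(x)$ to $F(x')$. Since $u_\theta'\geq1-u_\theta^2$, we have $u_\theta(t)\geq u_\theta(0)+\frac12(1-u_\theta(0)^2)\tanh t$. So $\int u_\theta(t)\,d\nu_x\geq\frac14\tanh t$. At $t=d(F(x),F(x'))$ the integral against $\nu_{x'}$ vanishes. Hence $\frac14\tanh t\leq\|\nu_x-\nu_{x'}\|\leq e^{md(x,x')}-1$.
\end{proof}

We use the following result of Cheeger--Colding \cite{CC} and Cheeger--Jiang--Naber \cite[Theorem 7.10]{CJN}. See \cite{HH} for the statement for an arbitrary splitting map. Either hypothesis makes $u$ an almost splitting map on a smaller ball.

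\begin{theorem}\label{thm:chart}
For each $\epsilon>0$ there is $\eta(n,\epsilon)>0$ with the following property. Let $B(p,8)$ be a ball in a complete $n$-manifold with $\Ric\geq-\eta$, and let $u:B(p,8)\to\R^n$ be harmonic with $u(p)=0$. Suppose that $\fint|du^*du-I|\leq\eta$, or that $u$ is an $\eta$-Gromov--Hausdorff approximation to $B(0,8)$. Then on $B(p,3)$ the map $u$ is a smooth embedding which distorts distances by at most $\epsilon$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We first lift the hypothesis, as in \cite{KW}. Let $j$ be the number of deck transformations moving $\til x$ by less than $2$. A point of $B(x,1)$ has at most $j$ lifts in $B(\til x,1)$ and at least $j$ lifts in $B(\til x,3)$. So $\fint_{B(\til x,1)}\omega\leq C\delta$.

In what follows, $o(\cdot)$ refers to letting first $\delta\to0$ and then $r\to0$. The set $\mathcal G=\{z\in B(\til x,1):\omega(z)\leq\sqrt\delta\}$ has almost full measure, and it is $o(r)$-dense in $B(\til x,\frac12)$. Lemmas \ref{lem:point} and \ref{lem:lip} apply at its points.

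Fix any $p\in B(\til x,\frac14)$, and normalize so that $P_\theta(p)=1$ and $B_\theta(F(p))=0$. Put $\beta_\theta=-\frac1m\log P_\theta$ and $h_\theta=\beta_\theta-B_\theta\circ F$. On $\mathcal G$ we have $\int|\nabla h_\theta|^2d\nu_p\leq C\sqrt\delta$. By Lemma \ref{lem:lip}, the restriction of $h_\theta$ to $\mathcal G\cap B(p,20r)$ has a $C$-Lipschitz extension, which differs from $h_\theta$ by $o(r)$ on $B(p,10r)$. Apply Buser's Poincar\'e inequality \cite{Bus} to these extensions. Since they are uniformly Lipschitz, we obtain
\[
\int|h_\theta(z)|\,d\nu_p=o(r)\qquad\text{uniformly for }z\in B(p,10r).
\]

Let $U=\exp_{F(p)}^{-1}\circ F$, so that $|U|\leq Cr$ on this ball, and write $\xi_\theta=\nabla B_\theta(F(p))$. By convexity, $B_\theta\circ F\geq\ip{\xi_\theta,U}$. The right side has $\nu_p$-integral zero. The left side has integral $o(r)$, because $\int P_\theta\,d\nu_p=1$ gives $\int\beta_\theta\,d\nu_p=O(r^2)$. So the two sides differ by $o(r)$ in $L^1(\nu_p)$, and hence in $L^2(\nu_p)$. Thus the harmonic map
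\[
\Psi:B(p,10r)\to L^2(\nu_p),\qquad\Psi(z)(\theta)=\tfrac1m(1-P_\theta(z)),
\]
satisfies $\Psi=\ip{\xi,U}+o(r)$.

Let $\Pi$ be the orthogonal projection onto $W=\{\ip{\xi,v}:v\in T_{F(p)}\til N\}$, a space of dimension at most $n$. The map $(1-\Pi)\Psi$ is harmonic and is $o(r)$. By the Cheng--Yau estimate, its differential is $o(1)$ on $B(p,8r)$. Also $d\Psi^*d\Psi=H'+O(r)$. Hence the harmonic map $u=\sqrt n\,\Pi\Psi$ has bounded differential on $B(p,8r)$, and $du^*du=I+o(1)$ at the points of $\mathcal G$. It follows that $\dim W=n$ and that Theorem \ref{thm:chart} applies at scale $r$. So $d_pu$ is invertible. If $d_pF(v)=0$, then $Lv=0$ by \eqref{eq:dF}, which says that $d_pu(v)=0$. Therefore $d_pF$ is invertible.

Now let $p\in\mathcal G$. Then $v\mapsto\sqrt n\ip{\xi,v}$ is within $o(1)$ of an isometry onto $W$, and under this identification $U=u+o(r)$. So on $B(p,3r)$ we have $d(F(p),F(z))=|U(z)|=d(p,z)+o(r)$. Since $u$ is an embedding, degree theory gives $F(B(p,s))\supset B(F(p),s-o(r))$ for $s\leq r$. The remaining assertions follow from the density of $\mathcal G$ and Lemma \ref{lem:lip}.
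\end{proof}

\begin{corollary}\label{cor:conv}
Consider a sequence of maps $f_i$ as above and points $x_i\in M_i$. Suppose that for each $D$ the averages $\fint_{B(x,1)}\omega$ tend to zero uniformly for $x\in B(x_i,D)$. Then $(\til M_i,\til x_i)$ and $(\til N_i,F_i(\til x_i))$ converge to $\Hy^n$ in the pointed Gromov--Hausdorff sense, and $F_i$ subconverges to an isometry.
\end{corollary}

\begin{proof}
Iterate Theorem \ref{thm:local} along geodesics of $\til M_i$ and of $\til N_i$. On bounded sets this gives $d(F_i(z),F_i(z'))\leq d(z,z')+o(1)$, and $F_i(B(\til x_i,D))\supset B(F_i(\til x_i),D-o(1))$. Since $|\Jac F_i|\leq1$ and $K_{g_o}\leq-1$, we get $\vol B(\til x_i,D)\geq V(D)-o(1)$. Balls of almost maximal volume are close to hyperbolic balls \cite{CC}, so $\til M_i\to\Hy^n$.

Normal coordinates give a $1$-Lipschitz map $\til N_i\to\Hy^n$ taking balls about the base point onto balls of the same radius. Its composition with $F_i$ subconverges to a $1$-Lipschitz map of each closed hyperbolic ball about the base point onto itself. Such a map is an isometry, so the distortion of $F_i$ tends to zero.
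\end{proof}

For hyperbolic targets we also need to know that the tension field $\tau=\tr\nabla dF$ is of the order of $\omega$, rather than $\sqrt\omega$.

\begin{lemma}\label{lem:tension}
If $g_o$ is hyperbolic, then $\int_{\{H\leq I/2\}}|\tau|\leq CE$.
\end{lemma}

\begin{proof}
Here $F$ is smooth, $A=I-H$ and $\nabla_v\xi=dF(v)-\ip{\xi,dF(v)}\xi$. We work where $H\leq\frac34I$. Apply the Laplacian to $\int\xi P_\theta\,d\nu_{x_0}=0$, and differentiate $H$. Using \eqref{eq:dF}, we find
\begin{align*}
A\tau&=-2\int\bigl(|dF^*\xi|^2+m\ip{\xi,dF(a)}\bigr)\xi\,d\nu_x,\\
\nabla_vH&=-\int\ip{Z,v}\,\xi\otimes\xi\,d\nu_x,\qquad Z=2\,dF^*\xi+ma .
\end{align*}
Put $s=\ip{Q^*\xi,(S-I)Q^*\xi}$. By Lemma \ref{lem:point}, $|dF^*\xi|^2=1+2s$ and $\ip{\xi,dF(a)}=1+s$, up to errors $O(\omega)$ in $L^1(\nu_x)$. So with $H_3=\int\xi\otimes\xi\otimes\xi\,d\nu_x$ we have
\[
|\tau|\leq C(\omega+\sqrt\omega\,|H_3|),\qquad|H_3|\leq C(|\nabla H|+\sqrt\omega).
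\]
Next,
\[
\Delta H=-\int\bigl(P_\theta^{-1}\dv(P_\theta Z)\,\xi\otimes\xi+\nabla_Z(\xi\otimes\xi)\bigr)d\nu_x .
\]
Both $\nabla_Z\xi$ and
\[
P_\theta^{-1}\dv(P_\theta Z)=2\bigl(\ip{\xi,\tau}+|dF|^2-|dF^*\xi|^2-m\ip{\xi,dF(a)}\bigr)
\]
are $O(\sqrt\omega)$ in $L^1(\nu_x)$. Hence $|\Delta H|\leq C\sqrt\omega$.

Let $\eta$ be a Lipschitz function of the top eigenvalue of $H$, equal to $1$ below $\frac12$ and to $0$ above $\frac34$. Then $|\nabla\eta|\leq C$. Integrating $\eta^2\ip{H-\frac1nI,\Delta H}$ by parts over $M$ gives $\int\eta^2|\nabla H|^2\leq CE$. The lemma follows by Cauchy--Schwarz.
\end{proof}

\section{Estimates on the thin part}\label{sec:thin}

A nontrivial cyclic subgroup of $\Gamma$ has an axis in $\til N$. The geodesic rays leaving the axis orthogonally will be called \emph{radial}.

\begin{lemma}\label{lem:start}
If $E\leq c$, there is a good point $x_0$ with $\ell(F(x_0))\geq\mu$.
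\end{lemma}

\begin{proof}
Let $N_0\subset N$ be the set of points with no good preimage. By \eqref{eq:bad}, $\deg f\cdot\vol(N_0)\leq CE$. By \eqref{eq:isol}, $\deg f\cdot\vol(N)=\vol(M)-E\geq c$. So $\vol(N_0)\leq CE\vol(N)$.

Let $N_1=\{\ell<\mu\}\setminus N_0$. By Lemma \ref{lem:marg}(1), the short elements at a lift of a point of $N_1$ determine an axis. Push the point a distance $\mu$ radially outward. Two points with the same image are at most $2\mu$ apart, so they have the same axis and therefore coincide. This map, defined almost everywhere on $N_1$, is thus injective. It expands volume by at least $e^{(n-2)\mu}$. So $\vol(N_1)\leq e^{-\mu}\vol(N)$, and $N_0\cup N_1\neq N$ when $E$ is small.
\end{proof}

The next lemma is where $n\geq4$ enters. For a cyclic group $Z<\Gamma$ put $\ell_Z(y)=\min_{\gamma\in Z\setminus1}d(y,\gamma y)$.

\begin{lemma}\label{lem:tube}
Let $n\geq4$ and $\min\ell_Z\leq\mu/2$. Then $\Sigma=\{\ell_Z=\mu\}/Z$ is connected. If its $\mu/8$-neighborhood in $\til N/Z$ has volume at most $V$, then $\{\ell_Z\leq\mu\}/Z$ has diameter at most $D(n,V)$.
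\end{lemma}

\begin{proof}
Let $\rho$ be the distance to the axis. Then $\Hess(\sinh\rho)\geq\sinh\rho\cdot g_o$. Apply this along the chord from $y$ to $\gamma y$. It shows that the displacement $d=d(y,\gamma y)$ grows along radial rays at a rate at least $2\tanh\rho\,\tanh(d/2)$. Since $\ell_Z\leq\mu/2+2\rho$, the function $\ell_Z$ grows at a rate at least $c$ wherever $\ell_Z\geq3\mu/4$. So $\Sigma$ is a radial graph, homeomorphic to $S^{n-2}\times S^1$. Moreover, the radial retraction $\pi$ of the $\mu/8$-neighborhood onto $\Sigma$ moves a point at distance $s$ from $\Sigma$ by at most $Cs$.

Balls of radius $s\leq\mu/8$ centered on $\Sigma$ are convex and have volume at least $cs^n$. Hence the spaces $\Sigma$, with the distance of $\til N/Z$, form a Gromov--Hausdorff precompact family. If the lemma fails, take a Cauchy sequence $\Sigma_j$ of counterexamples with tube diameters tending to infinity. We argue as in \cite{Pet}. For large $i,j$, centers of mass followed by $\pi$ give continuous Gromov--Hausdorff approximations $h_{ij}:\Sigma_i\to\Sigma_j$ with $h_{ji}h_{ij}$ close to the identity. Short geodesics followed by $\pi$ show that $h_{ji}h_{ij}$ is homotopic to the identity.

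Fix a large $i$ and an essential map $s:S^{n-2}\to\Sigma_i$. Then $h_{ij}s$ is essential in $\Sigma_j$. Since $n\geq4$, it lifts to $\til N_j$, and the lift is essential in the complement of the axis. The sphere is a union of a fixed number of connected sets whose images have diameter less than $\mu/8$. So the lift lies in a ball of radius independent of $j$. This ball is contractible and must therefore meet the axis. Since $\Sigma_j$ has bounded diameter, $\rho$ is bounded on $\Sigma_j$. So the tubes have bounded diameter, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}(2)]
Take $x_0$ from Lemma \ref{lem:start}, and let $\Omega$ be the component of $\{\ell>\mu/2\}\subset N$ containing $F(x_0)$. If $E\leq c$, Lemma \ref{lem:marg} shows that every point of $\overline\Omega$ has a good preimage. Since $\vol(N)\leq CV$, the diameter of $\Omega$ is bounded in terms of $n$ and $V$.

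Let $y$ lie over $\partial\Omega$, and let $Z$ be the maximal cyclic group containing $\Gamma_y(10\mu)$. Lifting a path in $\Omega$ that runs to $F(x_0)$, we find a point of $\{\ell_Z=\mu\}$ over $\Omega$. At any point $y'$ of $\{\ell_Z=\mu\}$ over $\overline\Omega$ we have $\Gamma_{y'}(10\mu)\subset Z$, so $\ell(y')=\mu$. By connectedness, all of $\{\ell_Z=\mu\}$ lies over $\Omega$. The same inclusion, together with the malnormality of $Z$, shows that the $\mu/8$-neighborhood of $\Sigma$ embeds in $N$. So Lemma \ref{lem:tube} applies. The union of $\Omega$ and the images of these finitely many tubes is open and closed. Hence $N$ has diameter at most $D(n,V)$.

Now apply Lemma \ref{lem:marg}(2) and (3) in steps of length $r_0/8$ along geodesics from $F(x_0)$. If $E\leq c(n,V)$, we find that $\cN\leq C(n,V)$ on all of $N$. Since $\cN\geq r_0/4\ell$, this bounds $\injrad(g_o)$ from below, and Theorem \ref{thm:vol}(1) applies.
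\end{proof}

For the rest of this section $g_o$ is hyperbolic, $n\geq4$, and $10\mu$ is also less than the Margulis constant of $\Hy^n$. Define the \emph{level} of $y\in\Hy^n$ by
\[
\lambda(y)=\log\sum_{\gamma\in\Gamma}\bigl(1-d(y,\gamma y)/\mu\bigr)_+ ,
\]
and put $\Hy_\Lambda=\{\lambda\leq\Lambda\}$. A packing argument gives $e^{\lambda(y)}\leq|\Gamma_y(\mu)|$ and $|\Gamma_y(D)|\leq C(D)e^{\lambda(y)}$.

The components of $\{\lambda>0\}$ are the Margulis tubes. In a tube, $\lambda$ is constant on the axis and strictly decreasing along radial rays. So $\Hy_\Lambda$ is a retract of the complement of a locally finite family of disjoint geodesics, and it is simply connected.

\begin{lemma}\label{lem:level}
Let $k=\lfloor(n+1)/2\rfloor$.
\begin{enumerate}
\item $|\lambda(y)-\lambda(y')|\leq k\,d(y,y')+C$ for all $y,y'$.
\item If $y$ lies in a tube and $y'$ lies on the radial segment from the axis to $y$, then $\lambda(y)\leq\lambda(y')-d(y,y')+C$.
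\item Let $o$ lie in a tube. Let $\mathcal C$ be the set of points of that tube whose direction from $o$ makes an angle at least $\vartheta$ with both ends of the axis. Then $\lambda(y)\leq\lambda(o)-d(o,y)+C(\vartheta)$ on $\mathcal C$, and each $\Gamma$-orbit meets $\mathcal C$ in at most $C(\vartheta)e^{\lambda(o)}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the stabilizer of a tube. In the hyperboloid model, $\gamma\in Z$ is a translation of length $s$ composed with rotations by angles $\phi_1,\dots,\phi_{k-1}\in[-\pi,\pi]$, in orthogonal planes that depend only on $Z$. Let $\rho_0$ be the distance from $y$ to the axis, and $\rho_j$ its distance to the fixed subspace of the rotations in the $j$-th plane. Then
\[
\cosh d(y,\gamma y)-1=\cosh^2\!\rho_0\,(\cosh s-1)+\sum_{j=1}^{k-1}\sinh^2\!\rho_j\,(1-\cos\phi_j).
\]

(1) For $y$ in the tube, the parameters of the elements of $\Gamma_y(\mu)$ lie in a box with sides $C/\cosh\rho_j(y)$, $0\leq j<k$. Cut it into at most $Ce^{kd(y,y')}$ boxes with sides at most $c/\cosh\rho_j(y')$. Two elements in the same small box differ by an element of $\Gamma_{y'}(\mu/2)$. This gives $\lambda(y)\leq\lambda(y')+kd(y,y')+C$, which is trivial when $y$ lies in no tube.

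(2) Let $d=d(y,y')$. By the formula, the elements of $\Gamma_y(\mu)$ move $y'$ by at most $Ce^{-d}$. So products of $j=\lceil e^d\rceil$ of them lie in $\Gamma_{y'}(C)$. Since $Z\cong\mathbb Z$, there are at least $j(|\Gamma_y(\mu)|-1)\geq\frac j2e^{\lambda(y)}$ such products.

(3) If $y\in\mathcal C$, then $o$ is within $C(\vartheta)$ of both rays from $y$ to the ends of the axis. It is therefore within $C(\vartheta)$ of the radial segment to $y$, and the inequality follows from (1) and (2). If also $\gamma y\in\mathcal C$, then $\gamma\in Z$, and both $o$ and $\gamma^{-1}o$ are close to this segment. They are at the same distance from the axis, so $d(o,\gamma o)\leq C(\vartheta)$.
\end{proof}

\section{Synthesis of the estimates}\label{sec:synthesis}

In this section $g_o$ is hyperbolic, $n\geq8$ and $E\leq1$. The assumption on the dimension says that $k\leq m-3$. We invert $F$ over $\Hy_\Lambda$ by induction on $\Lambda$. Put $R=\Lambda/(k+\frac12)$. Call $\Lambda$ \emph{admissible} if there is a continuous map $\sigma:\Hy_\Lambda\to\til M$ with $F\circ\sigma=\mathrm{id}$ such that:
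\begin{enumerate}
\item[(a)] At each $x$ in the image of $\sigma$, the map $d_xF$ is invertible, $H\leq\frac12I$, and $d(F(x),F(x'))\leq d(x,x')+\frac1{2k}$ whenever $d(x,x')\leq1$.
\item[(b)] If $\lambda(o)=\Lambda$, then at least half of $B(o,R)$, by volume, consists of points $y\in\Hy_\Lambda$ with $d(\sigma(o),\sigma(y))\leq R+1$.
\end{enumerate}

\begin{prop}\label{prop:key}
Consider a sequence of maps $f_i$ with admissible levels $\Lambda_i\to\infty$. Let $o$ have level $\Lambda_i$ for each $i$, as may be arranged by isometries of $\Hy^n$, and put $x_i=\sigma_i(o)$. Then $(\til M_i,x_i)$ converges to $\Hy^n$, and $F_i$ subconverges to an isometry.

If $d(x_i,x_i')$ is bounded, then at $x_i'$ we have $H\to\frac1nI$, and $dF_i$ is invertible for large $i$. Moreover, for each $D$,
\[
d(x_i',\sigma_i(y))-d(F_i(x_i'),y)\to0
\]
outside a subset of $B(o,R_i+D)$ whose relative volume tends to zero.
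\end{prop}

\begin{proof}
We drop the index $i$ and pass to subsequences freely. Let $(\rho,\theta)$ be polar coordinates about $o$, and let $d\theta$ be the round probability measure on $S^m$. We identify $y\in\Hy_\Lambda$ with $\sigma(y)$, and put
\[
t=\rho-R,\quad r=d(x',\cdot)-R,\quad w=t-r,\quad\eps=2e^{-R},\quad\m=\frac{\eps^m}{|S^m|}\vol_g .
\]
Bishop's inequality gives
\begin{equation}\label{eq:bishop}
\m\{r\leq s\}\leq e^{ms}/m .
\end{equation}
We may assume that the ends of the axis of the tube containing $o$ converge. Let $\cO$ be the complement in $S^m$ of their limits. Constants may now depend on the fixed data chosen below, but not on $i$.

\smallskip
\emph{Step 1: the defect is small.} Fix $D$ and a compact set $\cO'\subset\cO$. Let $y$ satisfy $\theta\in\cO'$ and $|t|\leq R/2+D$. If $y$ lies in the tube of $o$, then $\lambda(y)<\Lambda$ for large $i$, by Lemma \ref{lem:level}(3). Otherwise the segment from $o$ to $y$ contains a point of level zero, so that
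\begin{equation}\label{eq:out}
\Lambda+\lambda(y)\leq k(R+t)+C .
\end{equation}
This again gives $\lambda(y)<\Lambda$. So $\sigma$ is defined near all these points.

We claim that $y$ lies in the tube of $o$ if $t\leq D$, and also if both $r\leq D$ and $r+t\leq D$. In the first case \eqref{eq:out} is impossible, as $\Lambda=(k+\frac12)R$. In the second, follow a minimal geodesic from $\sigma(y)$ to $x=\sigma(o)$. Until its image under $F$ first reaches level $\Lambda$, it stays in the image of $\sigma$. So (a) and Lemma \ref{lem:level}(1) give
\[
\Lambda-\lambda(y)\leq(k+\tfrac12)(R+r)+C .
\]
Adding \eqref{eq:out} would give $(2k+1)R\leq(2k+\frac12)R+C$, which is false for large $i$.

Let $\mathcal U$ be the set of points covered by the claim. By Lemma \ref{lem:level}(3), it projects at most $Ce^\Lambda$-to-one to $N$, and hence also to $M$. Lemma \ref{lem:tension} and $k\leq m-3$ now give
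\begin{equation}\label{eq:small}
\int_{\mathcal U}(\omega+|\tau|)\,d\m\leq C\eps^me^\Lambda\leq C\eps^{5/2}.
\end{equation}
In particular, $\m\to e^{mt}dt\,d\theta$ in total variation on compact subsets of $\R\times\cO$.

\smallskip
\emph{Step 2: an energy inequality.} With $Q$ as in Lemma \ref{lem:point}, put
\[
Y=Q^*\partial_\rho,\qquad q=|\nabla r-Y|,\qquad\kappa=|\nabla t|^2-1,\qquad X=\Jac F\cdot dF^{-1}\partial_\rho .
\]
All of these are bounded, and $\kappa=O(\sqrt\omega)$. Lemma \ref{lem:point} gives $X+\nabla t=2Y+O(\omega)$ and
\begin{align*}
\ip{\nabla r,\nabla t}&=1-\tfrac12q^2+\tfrac12\kappa+O(\omega+q\sqrt\omega),\\
\ip{\nabla r,X}&=1-\tfrac12q^2-\tfrac12\kappa+O(\omega+q\sqrt\omega).
\end{align*}
Also $Xt=1-\omega$ and $X\theta=0$. For a function $\zeta(\theta)$, write $|D\zeta|$ for the norm of its spherical gradient. Then
\begin{equation}\label{eq:tang}
|\ip{\nabla\zeta,\nabla t}|\leq C(n)|D\zeta|\,\eps e^{-t}\sqrt\omega,\qquad
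|\ip{\nabla\zeta,\nabla r}|\leq C(n)|D\zeta|\,\eps e^{-t}(q+\sqrt\omega).
\end{equation}
We shall integrate by parts in the three relations
\begin{align}
\Delta r&\leq m\coth(R+r),\label{eq:I}\\
\dv X&=m(1-\omega)\coth\rho,\label{eq:II}\\
\Delta t&=(m-\kappa)\coth\rho+O(\omega+|\tau|).\label{eq:III}
\end{align}
The first is Laplacian comparison, in the sense of distributions. The second is the change of variables formula for the divergence. The third is the chain rule, with $|dF|^2=n+O(\omega)$.

Let $\alpha=(m-2)/2$ and $\psi=e^{\alpha w}$. Fix $b>0$, a function $\zeta\in C_c^\infty(\cO)$ and a nonzero function $\Phi\in C_c^\infty(\R)$, with $\zeta,\Phi\geq0$. Set
\[
\phi(s)=\Phi(s)+\tfrac12\int_s^\infty\Phi,\qquad G_0(w)=\frac{(\psi-b)_+}{1+b\psi},\qquad G(w)=(1+w/R)\,G_0(w).
\]
Then $2\phi'=2\Phi'-\Phi$ and $\phi'^2+\Phi'^2\leq C\phi$. Our test functions are
\[
\chi=\phi(r+t)\,G(w)\,\zeta^2,\qquad\hat\chi=\Phi(r+t)\,G(w)\,\zeta^2 ,
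\]
each multiplied by a cutoff in $r$ which is $0$ for $r\leq-R/2-1$ and $1$ for $r\geq-R/2$. By \eqref{eq:bishop}, the derivative of the cutoff contributes only $O(e^{-mR/2})=o(\eps^2)$, and we suppress it.

The supports are compact. On them $r\leq C$, $r+t\leq C$, $|t|\leq R/2+C$ and $-C\leq w\leq R+C$, so \eqref{eq:small} applies. There $G$ and $G'$ are bounded, and
\begin{equation}\label{eq:G}
G^2\leq CR\,G',\qquad G^2\leq C(n)\,\psi\,G' .
\end{equation}
All integrals in this step are taken over this region, where $\psi>b$, and with respect to $\m$.

Subtract \eqref{eq:II} from \eqref{eq:I} and test against $\chi$. Since $\chi_t-\chi_r=2\zeta^2\phi G'$ and $\chi_t+\chi_r=2\zeta^2\phi'G$, we get
\begin{multline*}
\int\zeta^2\phi G'q^2\leq\int m\chi\bigl(\coth(R+r)-\coth(R+t)\bigr)\\
+\int\phi G\ip{\nabla\zeta^2,\nabla r}+\int\kappa\,\zeta^2\phi'G+\mathcal E .
\end{multline*}
Here $\mathcal E$ denotes any quantity bounded by
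\[
o(\eps^2)+C\int q\sqrt\omega\,\zeta^2\bigl(\sqrt\phi\,G+\phi G'\bigr).
\]
The term containing $\kappa$ is a priori of the order of $\sqrt\omega$, which is too large. To remove it, subtract \eqref{eq:II} from \eqref{eq:III} and test against $\hat\chi$. The terms in $q^2$ cancel. Also $\int\sqrt\omega\,\eps e^{-t}=o(\eps^2)$, by Cauchy--Schwarz, \eqref{eq:bishop} and \eqref{eq:small}. What remains is
\[
\mathcal E=\int\kappa\,(\hat\chi_t+\hat\chi_r-\hat\chi)=2\int\kappa\,\zeta^2\phi'G .
\]

Fix $\delta\in(0,1)$. By the first inequality in \eqref{eq:G}, and since $R\eps^{5/2}=o(\eps^2)$, the errors $\mathcal E$ total at most $\frac\delta2\int\zeta^2\phi G'q^2+o(\eps^2)$. We absorb the term containing $\nabla\zeta^2$ in the same way, using \eqref{eq:tang} and the second inequality in \eqref{eq:G}. As $\coth(R+r)=1+\frac12\eps^2e^{-2r}(1+o(1))$, and similarly for $t$, we obtain
\begin{equation}\label{eq:energy}
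(1-\delta)\int\zeta^2\phi G'\frac{q^2}{\eps^2}\leq\int\phi\,e^{-2t}\Bigl[\frac m2\zeta^2G\,(e^{2w}-1)+\frac{C(n)}\delta|D\zeta|^2\psi\Bigr]+o(1).
\end{equation}
The integrand on the right is at most $C(e^{-2r}+e^{-(m-4)r})$ in absolute value. So by \eqref{eq:bishop} the right side is bounded, and the part where $r\leq-D$ tends to zero uniformly as $D\to\infty$.

\smallskip
\emph{Step 3: the limit on the sphere.} Varying $b$, $\zeta$ and $\Phi$, we see that $q/\eps$ is bounded in $L^2(\m)$ wherever $(t,\theta,w)$ stays in a compact set. Where $\omega\leq c$, the hyperbolic gradient of $w$ satisfies
\[
\bigl(w_t^2+|Dw|^2/\sinh^2\!\rho\bigr)^{1/2}\leq q+C\sqrt\omega .
\]
Where $\omega>c$, its norm is at most $C/|\Jac F|$. By \eqref{eq:small}, the latter set contributes $O(\eps^{3/2})$ to $\int(|w_t|+|Dw|)\,dt\,d\theta$ on compact sets.

Thus the truncations of $w$ are bounded in $W^{1,1}_{\rm loc}(\R\times\cO)$, and their $t$-derivatives tend to zero. So $w$ subconverges almost everywhere to a function $w(\theta)\in[-\infty,\infty]$, whose truncations lie in $W^{1,2}_{\rm loc}(\cO)$. For the rest of the proof, $w$ and $\psi=e^{\alpha w}$ denote the limits. Let $p=2m/(m-2)$. By \eqref{eq:bishop},
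\begin{equation}\label{eq:mass}
\int\psi^p\,d\theta=m\iint_{t<w(\theta)}e^{mt}\,dt\,d\theta\leq\liminf m\,\m\{r<0\}\leq1 .
\end{equation}
By (b), $\psi$ is not identically zero.

Pass to the limit in \eqref{eq:energy}, using lower semicontinuity on the left, where $q/\eps$ bounds $e^{-t}|Dw|$ in the limit. The integral $\int\phi(2t-w)e^{(m-2)t}dt$ is a positive constant times $\psi$. So
\begin{multline*}
(1-\delta)\int\zeta^2\psi\,G_0'\,|Dw|^2\,d\theta\leq\frac m2\int\zeta^2\psi\,G_0\,(e^{2w}-1)\,d\theta\\
+\frac{C(n)}\delta\int|D\zeta|^2\psi^2\,d\theta .
\end{multline*}
Let $b\to0$. Then let $\zeta\to1$ with $\|D\zeta\|_{L^m}\to0$, which is possible since $S^m\setminus\cO$ is finite; the last term tends to zero by H\"older's inequality. Finally let $\delta\to0$. We find that $\psi\in W^{1,2}(S^m)$ and
\[
\int\Bigl(\frac4{m(m-2)}|D\psi|^2+\psi^2\Bigr)d\theta\leq\int\psi^p\,d\theta .
\]
The sharp Sobolev inequality on $S^m$ \cite{Lie} says that the left side is at least $(\int\psi^p)^{2/p}$. Equality holds only for multiples of the functions $e^{-\alpha B_\theta(o')}$ with $o'\in\Hy^n$, where $B_\theta(o)=0$. Since $0<\int\psi^p\leq1$, we must have equality and $\int\psi^p=1$. Therefore $w=-B_\theta(o')$ for some $o'$.

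Equality in \eqref{eq:mass} now gives $\vol B(x',R)/V(R)\to1$. It also shows that the coordinates $(t,\theta)$ account for all of this volume in the limit. Moreover,
\begin{equation}\label{eq:dist}
d(x',\sigma(y))-d(o',y)\to0\quad\text{in measure, locally in }\R\times\cO .
\end{equation}

\smallskip
\emph{Step 4: the harmonic measure at $x'$.} We first show that $\nu_{\sigma(t,\theta)}$ concentrates at $\theta$. Let $\zeta\geq0$ be continuous on $S^m$, and put $u(z)=\int\zeta\,d\nu_z$. By Lemma \ref{lem:point},
\[
Xu=-m\int\zeta\ip{\xi,\partial_\rho}\,d\nu_z+O(\sqrt\omega).
\]
If $\theta$ is outside the support of $\zeta$, then $\xi\to\partial_\rho$ on that support. So $u_t+mu\to0$ in $L^1_{\rm loc}$ over such $\theta\in\cO$. Any weak limit of $u$ there has the form $u_0(\theta)e^{-mt}$ and is bounded on all of $\R$, so it vanishes. This proves the concentration.

For a nonnegative harmonic function, Laplacian comparison gives $u(x')\geq V(R)^{-1}\int_{B(x',R)}u$. Hence $\liminf\int\zeta\,d\nu_{x'}\geq\int\zeta e^{mw}d\theta$ for every continuous $\zeta\geq0$. So $\nu_{x'}$ converges weakly to the visual measure $e^{-mB_\theta(o')}d\theta$ of $o'$. It follows that $F(x')\to o'$ and $H\to\frac1nI$. With \eqref{eq:dist}, this proves the last assertion of the proposition.

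\smallskip
\emph{Step 5: conclusion.} The ball $B(x',R)$ has almost maximal volume, so $\til M_i\to\Hy^n$ by \cite{CC}. Let $x''$ be a second sequence at bounded distance from $x$, with $F(x'')\to o''$. By \eqref{eq:dist}, on all but a vanishing proportion of $B(x',R)$,
\[
d(x',z)-d(x'',z)=B_\theta(o')-B_\theta(o'')+o(1).
\]
The essential supremum over $\theta$ of the right side is $d(o',o'')$. The left side is at most $d(x',x'')$. It is at least $d(x',x'')-2\epsilon$ if a minimal geodesic from $x'$ to $z$ meets $B(x'',\epsilon)$. The directions of the minimal geodesics from $x'$ to $B(x'',\epsilon)$ have measure at least $c(\epsilon)$. Since the volume is almost maximal, such points $z$ fill a definite proportion of $B(x',R)$. So $d(x',x'')\to d(o',o'')$. Thus $F_i$ subconverges to an isometric embedding $\Hy^n\to\Hy^n$, which is an isometry.

Finally, consider the harmonic map $u(z)=-\frac nm\int\nabla B_\theta(F(x'))\,d\nu_z(\theta)$. By Step 4, it converges uniformly on bounded sets to the composition of this isometry with a smooth map $\Hy^n\to T_{o'}\Hy^n$, whose differential at $o'$ is the identity. Theorem \ref{thm:chart}, applied on a ball of small fixed radius, shows that $d_{x'}u=nL$ is invertible for large $i$. By \eqref{eq:dF}, so is $d_{x'}F$.
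\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}(3)]
We claim that there is $\Lambda_0(n)$ such that $\Lambda+1$ is admissible whenever $\Lambda\geq\Lambda_0$ is admissible. Otherwise take a sequence of counterexamples with $\Lambda\to\infty$. Proposition \ref{prop:key} holds for every choice of points $o$ of level $\Lambda$, and hence uniformly in $o$. So for any fixed $D$, eventually $F$ has a local inverse on $B(o,D)$ which takes $o$ to $\sigma(o)$.

By Lemma \ref{lem:level}(2), a point $y\in\Hy_{\Lambda+1}\setminus\Hy_\Lambda$ off the axes is joined to a point $o$ of level $\Lambda$ by a radial segment of bounded length. Define $\sigma(y)$ by lifting this segment, starting from $\sigma(o)$. This extends $\sigma$ continuously. A small ball with an axis removed is connected, so on it $\sigma$ agrees with a single local inverse. Thus $\sigma$ also extends across the axes contained in $\Hy_{\Lambda+1}$. All the new points of the image lie at bounded distance from points $\sigma(o)$. So Proposition \ref{prop:key} gives (a) and (b) for $\Lambda+1$. This contradiction proves the claim.

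It remains to start the induction. Fix $\Lambda\geq\Lambda_0$, depending only on $n$, so large that $\Hy_\Lambda$ contains at least half of $B(o,R)$ whenever $\lambda(o)=\Lambda$. This is possible by Lemma \ref{lem:level}(1) and (3). Choose $\Lambda'=\Lambda'(n)>\Lambda$ such that all these balls lie in $\Hy_{\Lambda'}$.

Let $x_0$ be given by Lemma \ref{lem:start}. We have $\cN\leq Ce^{\Lambda'}$ on $\Hy_{\Lambda'}$. So if $E$ is small, Lemma \ref{lem:marg}(3) shows that the component of $F^{-1}(\Hy_{\Lambda'}/\Gamma)$ through $x_0$ consists of good points, whose unit balls have volume at least $c$. This component covers $\Hy_{\Lambda'}/\Gamma$. Since $\Hy_{\Lambda'}$ is simply connected, we obtain a right inverse $\sigma$ on $\Hy_{\Lambda'}$.

As $E\to0$, Bishop--Gromov shows that Corollary \ref{cor:conv} applies uniformly at the points of the image of $\sigma$. This gives the distance bound in (a). It also gives (b), by lifting the segments issuing from $o$. Each point of the image is close to a point where $\omega$ is small, so $H\leq\frac12I$ there by Lemmas \ref{lem:point} and \ref{lem:lip}. Hence $\Lambda$ is admissible if $E\leq c(n)$.

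By induction, some level larger than $\max\lambda$ is admissible. The image of the corresponding map $\sigma:\Hy^n\to\til M$ is open and closed. So $F:\til M\to\Hy^n$ is a diffeomorphism, and $F:M\to N$ is a covering.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Take a sequence of maps with $\|N_i\|\leq V$ and $E_i\to0$. By the proof of Theorem \ref{thm:vol}(2), the $N_i$ have bounded diameter and injectivity radius bounded below. Moreover, all points of $M_i$ are good, and $v(g_i)$ is bounded below by Lemma \ref{lem:marg}. So Corollary \ref{cor:conv} applies at every point, and a subsequence of the $N_i$ converges to a closed hyperbolic manifold $Y$.

The convexity radii are bounded below, so centers of mass give homotopy equivalences $Y\to N_i$ for large $i$. Fill almost all of $Y$ with finitely many small disjoint balls, and compare with the corresponding balls in $N_i$. Since $K\leq-1$ on $N_i$, this gives $\liminf\vol(N_i)\geq\vol(Y)$. So the excess of $Y\to N_i$ tends to zero. By Theorem \ref{thm:vol}(1), $N_i$ is diffeomorphic to $Y$ for large $i$, and $M_i$ covers it.
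\end{proof}

Corollary \ref{cor:minmax} is the case in which $f$ is the identity. Theorem \ref{thm:vol}(3) gives a uniform price for any change of smooth topology, including the Farrell--Jones connected sums with exotic spheres.

\begin{corollary}
Let $(N,g_o)$ be a closed oriented hyperbolic manifold of dimension $n\geq8$. Let $M$ admit a degree one map to $N$ without being diffeomorphic to $N$. Then every metric on $M$ with $\Ric_g\geq-(n-1)g$ satisfies $\vol_g(M)>\vol_{g_o}(N)+c(n)$.
\end{corollary}

\begin{example}\label{ex:three}
We show that Theorem \ref{thm:vol}(1) is optimal for $n=3$. Let $X$ be the figure-eight knot complement, and $\hat X$ its double cyclic cover. Let $N_j$ be the Dehn filling of $X$ along the slope $s_j$ given by the meridian plus $j$ times the longitude. The preimage of $s_j$ in $\hat X$ is connected; let $M_j$ be the corresponding filling. The covering extends to a branched cover $f_j:M_j\to N_j$ of degree two. It is surjective on fundamental groups, so it is not homotopic to a covering.

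For large $j$ both manifolds are hyperbolic, with bounded volume. If $L_j$ is the normalized length of $s_j$, then that of its preimage is $\sqrt2L_j$. By Neumann and Zagier \cite{NZ}, filling along a slope of large normalized length $L$ lowers the volume by $(1+o(1))\pi^2L^{-2}$, and produces a core geodesic of length $(1+o(1))2\pi L^{-2}$. Hence
\[
E_j=\bigl(\tfrac32\pi^2+o(1)\bigr)L_j^{-2}=\bigl(\tfrac32\pi+o(1)\bigr)\injrad(N_j)\longrightarrow0 .
\]
Unit balls in $M_j$ have volume at least $c\,\injrad(M_j)\geq cL_j^{-2}$, so also $E_j\leq Cv(g_j)$. Thus neither term in Theorem \ref{thm:vol}(1) can be improved by more than a constant factor, and parts (2) and (3) fail in dimension three.
\end{example}

\end{document}
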